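\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sm}{\setminus}

\title{Making and breaking in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the threshold bias of any Maker-Breaker game with $N$ elements and winning sets can be approximated in polynomial time within a factor $N^{o(1)}$, and within a polylogarithmic factor if the winning sets have bounded size. The algorithm is a linear program, whose primal and dual solutions become deterministic polynomial-time strategies for Maker and for Breaker. Maker's strategy can pursue many goals at once. From it we obtain efficient deterministic strategies, at the optimal order of the bias, for the $H$-game of Bednarska and \L uczak and for the $K_r$-factor game for every $r\ge3$. The case $r=3$ answers a question of Allen, B\"ottcher, Kohayakawa, Naves and Person.
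\end{abstract}
\maketitle

\section{Introduction}

We study how to find the threshold bias of a Maker-Breaker game, and how to play the game well, with limited computation. So far, general results on the threshold have needed regularity assumptions, and the best strategies for Maker in the central examples have been random.

A \emph{game} consists of a finite board $X$ and a list of \emph{goals}, each of which is a non-empty family of non-empty subsets of $X$, called \emph{winning sets}. In each round Breaker claims up to $b$ unclaimed elements, and then Maker claims one. Maker wins if she eventually owns a winning set from every goal. The classical setting is that of a single goal. The \emph{threshold bias} is the largest $b\ge0$ for which Maker has a winning strategy. The \emph{size} of the game is the number of elements plus the number of winning sets, and its \emph{rank} is the largest size of a winning set. We call a strategy \emph{efficient} if it is deterministic and its moves can be computed in polynomial time.

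The threshold bias was introduced by Chv\'atal and Erd\H os~\cite{CE}, and computing it exactly is out of reach. Even for $b=1$, deciding the winner is PSPACE-complete~\cite{Sch}. This remains so for rank four~\cite{Gal}, while rank three is tractable~\cite{GGS}. The criterion of Erd\H os and Selfridge~\cite{ES} and Beck~\cite{Beck} gives an efficient strategy for Breaker, but it misses the threshold by a polynomial factor already when Maker wants a triangle in $K_n$.

For a fixed graph $H$ containing a cycle, let $m_2(H)$ be the maximum of $(e(H')-1)/(v(H')-2)$ over subgraphs $H'$ with at least three vertices. Bednarska and \L uczak~\cite{BL} proved that the \emph{$H$-game}, in which Maker wants a copy of $H$ in $K_n$, has threshold bias $\Theta(n^{1/m_2(H)})$. Kusch, Ru\'e, Spiegel and Szab\'o~\cite{KRSS} extended their method to hypergraphs satisfying suitable degree and codegree conditions. In both papers Maker plays at random. It follows that she has a deterministic winning strategy, but not that she has an efficient one. For recent work on constructive strategies for Breaker, see~\cite{SoSr}.

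When Maker wants a spanning graph, she must also defend every vertex. Ferber, Krivelevich and Naves~\cite{FKN} gave a random strategy which protects all degrees. Allen, B\"ottcher, Kohayakawa, Naves and Person~\cite{ABKNP} protected the neighbourhoods too, and deduced that Maker can build all spanning graphs of maximum degree $\Delta$ against bias $c(n/\log n)^{1/\Delta}$. Using their strategy, Liebenau and Nenadov~\cite{LN} showed that the $K_r$-factor game has threshold bias $\Theta(n^{2/(r+2)})$ for $r\ge4$, and conjectured that bias $cn^{2/(\Delta+3)}$ can be beaten for every graph of maximum degree $\Delta\ge3$. The authors of~\cite{ABKNP} asked for explicit deterministic strategies, even just for the triangle-factor game.

\subsection*{Our results}

Our main result applies to every game.

\begin{theorem}\label{thm:main}
There is a polynomial-time algorithm which, given a game of size $N$, finds integers $b_-$ and $b_+$, an efficient winning strategy for Maker at bias $b_-$, and an efficient winning strategy for Breaker at bias $b_+$, where
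\[b_+\le (b_-+1)\exp\big(O((\log N)^{2/3}\log\log N)\big)=(b_-+1)N^{o(1)}\,.\]
For games of any fixed rank $k$ one can achieve $b_+\le(b_-+1)(\log N)^{O(k^2)}$.
\end{theorem}

If Maker is to start instead, one simply runs the algorithm after each of her possible first moves.

Behind Theorem~\ref{thm:main} is a static criterion. A \emph{marking} of a set $A$ assigns to each $x\in A$ a set $\tau(x)$ with $x\in\tau(x)\subseteq A$, in such a way that no two distinct elements satisfy both $x\in\tau(y)$ and $y\in\tau(x)$. One should think of $\tau(x)$ as the part of $A$ which Maker gives away by claiming $x$. A random marked set $(A,\tau)$ is \emph{$(p,\sigma)$-good} if
\begin{itemize}
\item[(G1)] $\Prob(S\subseteq A)\le\sigma p^{|S|}$ for every non-empty $S\subseteq X$, and
\item[(G2)] $\Prob(S\subseteq A\mid x\in A,\ \tau(x)=D)\le p^{|S|}$ for every $S\subseteq X\sm D$, whenever the conditioning event has positive probability.
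\end{itemize}
Both are spreadness conditions in the sense of~\cite{FKNP}, and both can be written as linear inequalities in the distribution.

\begin{theorem}\label{thm:criterion}
There are absolute integer constants $C$ and $C'$ such that the following holds. Consider a game of rank at most $k$ and size at most $N$, where $N\ge2^{k+1}$. Let $q$ be a positive integer and let $\sigma=\lceil\log N\rceil^{-Ck}$.
\begin{itemize}
\item[(a)] If every goal has a $(1/q,\sigma)$-good random marked winning set, then Maker wins for all $b\le2^{-Ck}q$.
\item[(b)] Otherwise Breaker wins for all $b\ge(\log N)^{C'k^2}q$.
\end{itemize}
In time $2^{O(k^2)}N^{O(1)}$ one can decide which case holds and compute each move of the winner.
\end{theorem}

For fixed $k$ the bias in (a) loses only a constant factor, however many goals there are. This allows us to reach the exact order of the threshold in the games discussed above. In games on $K_n$, efficiency is measured in terms of $n$, and in the $F$-factor game we assume that $v(F)$ divides $n$.

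\begin{corollary}\label{cor:explicit}
In each of the following games on $K_n$ there is $c>0$ such that, for large $n$, Maker has an efficient winning strategy:
\begin{itemize}
\item[(a)] the $H$-game with $b\le cn^{1/m_2(H)}$, for any fixed $H$ containing a cycle;
\item[(b)] the $F$-factor game with $b\le cn^{2/(\Delta+3)}$, for any fixed $F$ of maximum degree $\Delta\ge3$;
\item[(c)] the $F$-factor game with $b\le c\sqrt n$, for any fixed $F$ of maximum degree $2$.
\end{itemize}
\end{corollary}

Up to the value of $c$, part (a) is optimal by~\cite{BL}, part (b) is optimal for cliques by~\cite{LN}, and part (c) is optimal for the triangle by~\cite{CE}. Thus (c) answers the triangle-factor question of~\cite{ABKNP}, and does so without the logarithmic loss of the random strategy.

The factor game has exponentially many winning sets, so (b) and (c) need a further argument. We derive them from a more general statement. Fix $\beta>0$, and for a vertex set $U$ in a graph write
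\[g(U)=|U|-\beta e(U)\,.\]
The graph is \emph{$\beta$-sparse} if $g(U)\ge2-\beta$ whenever $|U|\ge2$. For graphs containing a cycle this means $m_2\le1/\beta$. As in~\cite{SS}, a set $U$ is \emph{closed} if $g(U')\ge g(U)$ for all $U'\supseteq U$. A vertex $x$ of $F$ is \emph{$\beta$-protectable} if one can choose closed sets $U_e\supseteq e\cup\{x\}$, for $e\in E(F)$, such that
\begin{equation}\label{eq:anti}
\text{no two distinct edges $e,e'$ satisfy both $e\subseteq U_{e'}$ and $e'\subseteq U_e$.}
\end{equation}
If $F$ contains a cycle, let $\beta(F)$ be the largest $\beta$ for which $F$ has such a vertex. Finally, a \emph{link} for $F$ is a graph with two distinguished vertices, its \emph{tips}, such that deleting either tip leaves a graph with an $F$-factor. For example, duplicating a vertex of $F$ gives a link.

\begin{theorem}\label{thm:factor}
Let $F$ be a fixed graph with at least one edge, and let $n$ be large.
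\begin{itemize}
\item[(a)] Let $\beta\in(0,1)$ be rational. If $F$ has a $\beta$-protectable vertex and a $\beta$-sparse link, then for some $c>0$ Maker has an efficient winning strategy in the $F$-factor game with $b\le cn^\beta$.
\item[(b)] If $F$ contains a cycle, then Breaker has an efficient winning strategy in this game with $b=n^{\beta(F)}(\log n)^{O(1)}$.
\end{itemize}
If $F$ contains a cycle and $\delta(F)\le m_2(F)$, then {\rm(a)} applies with $\beta=\beta(F)$.
\end{theorem}

We do not obtain efficient strategies for arbitrary spanning graphs of bounded degree, so that part of the question in~\cite{ABKNP} remains open. It would also be interesting to know how far the factor $N^{o(1)}$ in Theorem~\ref{thm:main} can be reduced when the rank is unbounded.

\subsection*{Organisation}
Section~\ref{sec:prelim} contains our tools and Section~\ref{sec:outline} explains the ideas. We give Maker's strategy in Section~\ref{sec:maker}. In Section~\ref{sec:breaker} we give Breaker's strategy and prove Theorems~\ref{thm:main} and~\ref{thm:criterion}. Theorem~\ref{thm:factor} and Corollary~\ref{cor:explicit} are proved in Section~\ref{sec:factor}.

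\subsection*{Notation}
We write $\log$ for the binary logarithm. For a function $w$ on $X$ and $T\subseteq X$ we put $w(T)=\prod_{x\in T}w(x)$. We abbreviate $S\cup\{x\}$ and $S\sm\{x\}$ to $S+x$ and $S-x$. The sizes of linear-sized sets are treated as integers.

\section{Preliminaries}\label{sec:prelim}

Both players rely on the multiplicative weights method (see~\cite{AHK}), in the following form.

\begin{lemma}\label{lem:mw}
Let $I$ be a finite set, let $\ell\ge3\ln|I|$, and give each $i\in I$ the score $\pi_i=1$. Suppose that in each of a sequence of steps we are presented with numbers $u_i,v_i\in[0,1]$ such that $\sum_i\pi_i(u_i-v_i)\le0$, after which each $\pi_i$ is multiplied by $1+(u_i-v_i)/2$. Then, summing over the steps taken so far, $\sum u_i\le2\sum v_i+\ell$ for each $i$.
\end{lemma}
\begin{proof}
The total score never increases, so $\pi_i\le|I|$. On the other hand,
\[1+(u-v)/2\ge(1+u/2)(1-v/2)\ge(3/2)^u2^{-v}\]
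for $u,v\in[0,1]$. Now take logarithms.
\end{proof}

As in Spencer's balancing games~\cite{Spe}, this gives a deterministic substitute for a biased coin.

\begin{lemma}\label{lem:coin}
Let $p\in(0,1)$ be rational. Suppose that in each step each of $m$ \emph{counters} shows a rational value $a\in[0,1]$, and we must answer with a single bit $\xi$. If $\ell\ge3\ln(2m)$, there is an efficient rule which ensures, for every counter and at all times, that
\[\sum a\xi\le2p\sum a+\ell\qquad\text{and}\qquad p\sum a\le2\sum a\xi+\ell\,.\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:mw} with two indices for each counter, having $(u,v)=(a\xi,ap)$ and $(u,v)=(ap,a\xi)$. If $\xi$ were $1$ with probability $p$, then $\sum_i\pi_i(u_i-v_i)$ would have mean zero. So one of the two answers makes it non-positive.
\end{proof}

Next is a standard relative of the box game~\cite{CE}, known as the cup game (see~\cite{DS}).

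\begin{lemma}\label{lem:cups}
Some cups are initially empty. In each round a total of at most $I$ units is poured into them, and then the $b$ fullest cups are emptied. Cups may also leak at any time. After round $t$ no cup holds more than $I(1+\ln t)/b$ units.
\end{lemma}
\begin{proof}
Add infinitely many empty cups, and let $a_t(m)$ be the average content of the $m$ fullest cups after round $t$. Then $a_t(m)\le a_{t-1}(m+b)+I/(m+b)$. Hence $a_t(1)\le\sum_{i=1}^tI/(1+ib)$.
\end{proof}

Finally, we need a weak form of Haxell's matching theorem.

\begin{theorem}[Haxell~\cite{Hax}]\label{thm:haxell}
Let $\mathcal F_1,\dots,\mathcal F_m$ be families of $s$-element sets. Suppose that for each non-empty $I\subseteq[m]$, no set of at most $2s|I|$ elements meets all members of $\bigcup_{i\in I}\mathcal F_i$. Then one can choose pairwise disjoint sets, one from each $\mathcal F_i$.
\end{theorem}

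\section{Outline of the strategies}\label{sec:outline}

Consider the goal of putting a given vertex $v$ of $K_n$ in a triangle. Take a random triangle $vyz$, and mark it by $\tau(vy)=\{vy\}$, $\tau(vz)=\{vz\}$ and $\tau(yz)=\{vy,vz,yz\}$. The edge $yz$ gives away the whole triangle. Given $vy$, however, any prescribed pair of remaining edges has probability about $1/n$. So (G2) holds for $p$ of order $n^{-1/2}$, which is the density needed for the neighbourhood game of~\cite{ABKNP}.

As in~\cite{FKN,ABKNP}, Maker reveals a set of density $p$ one element at a time, giving priority to the elements which Breaker would most like to take. She replaces the coin by Lemma~\ref{lem:coin}. This keeps many polynomials under control, by an induction on their derivatives in the spirit of Kim and Vu~\cite{KV}. The difficulty is that claiming $x$ can suddenly make another element $y$ valuable, and Breaker moves next. We therefore measure the value of $y$ using only the elements of $\tau(y)$. If $x$ affects this value, then $x\in\tau(y)$ and so $y\notin\tau(x)$. By (G2) the effect of $x$ is then spread over about $1/p$ elements, of which Breaker can take only $b$. A second moment replaces the pointwise bounds here, and this is why no logarithm is lost.

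If no good distribution exists, linear programming duality gives, for each pair $(x,D)$, a light family of sets which Breaker should block. The order in which Maker claims a winning set defines a marking of it. From this we deduce that some move of hers exposes one of these sets while it is still incomplete. Breaker ensures that few sets are exposed in each round, and destroys them by playing cup games.

For factors, Maker first protects every vertex by giving it many copies of $F$ in a small reservoir. She then builds an absorber for the reservoir and tiles almost all other vertices. The few remaining vertices are covered using the reservoir.

\section{Making without coins}\label{sec:maker}

In this section a goal is simply a random marked set on an explicitly given finite probability space. A \emph{weighting} is a family $P=(m_T)$ of non-negative numbers indexed by subsets of $X$. Its \emph{mass} is $|P|=\sum_Tm_T$. It is \emph{$L$-spread} if $\sum_{T\supseteq S}m_T\le Lp^{|S|}$ for all non-empty $S$. All numbers in the input are rational.

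\begin{theorem}\label{thm:maker}
There is an absolute constant $C_0$ such that the following holds. Suppose we are given some $(p,\sigma)$-good goals with $1\le|A|\le k$, and some $\sigma$-spread weightings of sets of size at most $k$, called \emph{tests}. Let $N\ge2^{k+1}$ bound $|X|$ plus the total number of outcomes and weighted sets. Suppose that it is Maker's turn, that Breaker owns the set $B_0$, that $b\ge1$, and that
\[\sigma\le(\log N)^{-C_0k},\qquad bp\le2^{-C_0k},\qquad \E|A\cap B_0|\le2^{-C_0k}\ \text{ for each goal.}\]
Then Maker has an efficient strategy to own, within $2p|X|+C_0\log N$ rounds, a set $M$ such that
\begin{itemize}
\item[(i)] $\E\big[p^{-|A|}\one(A\subseteq M)\big]\ge2^{-k-1}$ for each goal, and
\item[(ii)] $\sum_{T\subseteq M}m_Tp^{-|T|}\le25^k|P|+\sigma(\log N)^{C_0k}$ for each test $P$.
\end{itemize}
\end{theorem}

At the start of a game we have $|B_0|\le b$, and the condition on $B_0$ then follows from (G1).

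\subsection*{Maker's strategy: polynomials and counters}

Initially all elements are \emph{open}. The elements of $B_0$ are then declared \emph{lost}, one at a time, and later so is any open element which Breaker claims. On her turn Maker repeatedly selects an open element and either \emph{rejects} it ($\xi=0$) or \emph{accepts} it ($\xi=1$). Her turn ends when she accepts an element, which she claims. If she already owns it, she makes an arbitrary move instead. She ignores Breaker's claims of rejected elements. The strategy ends when no element is open, and $M$ is the set of accepted elements.

We use two weight functions:
\[
\begin{array}{c|ccc}
&\text{open}&\text{accepted}&\text{rejected or lost}\\\hline
w&5&1+1/p&1\\
w^-&1/2&1/p&0
\end{array}
\]
We may assume $p\le1/4$, so that $w^-\le w$ and $1\le w\le2/p$. For a weighting $P$ we also write $P$ for the current value of $\sum_Tm_Tw(T)$, and we put $\partial_SP=\sum_{T\supseteq S}m_Tw(T\sm S)$.

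Fix a goal. Maker wants to keep $Z=\E\,w^-(A)$ large. We write $\partial_xZ=\E[\one(x\in A)w^-(A-x)]$. A \emph{pin} is a pair $\gamma=(x,D)$ for which the event $\{x\in A,\ \tau(x)=D\}$ has positive probability $m_\gamma$. Let $\E_\gamma$ denote expectation over two independent samples $A,A'$, each conditioned on this event. Define
\begin{gather*}
Z_\gamma=\E_\gamma\,w(A\sm D),\qquad Q_\gamma=\E_\gamma\Big[(2/p)^{|(A\cap A')\sm D|}\,w\big((A\cup A')\sm D\big)\Big],\\
Q=\sum_\gamma m_\gamma w(D)Q_\gamma\,,\\
f(x)=\sum_{\gamma=(x,D)}m_\gamma w(D-x),\qquad h(x)=\sum_{\gamma=(x,D)}m_\gamma w(D-x)Q_\gamma\,.
\end{gather*}
Note that $Q$ is a weighting of the sets $A\cup A'$. Since $1\le w\le 2/p$, we have $1\le Z_\gamma\le Z_\gamma^2\le Q_\gamma$. Splitting $\partial_xZ$ according to the pin at $x$, and using $Z_\gamma\le\lambda+Z_\gamma^2/\lambda$, we get for every $\lambda>0$
\begin{equation}\label{eq:compare}
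f(x),\ \partial_xZ\le h(x)\le\partial_xQ\qquad\text{and}\qquad\partial_xZ\le\lambda f(x)+h(x)/\lambda\,.
\end{equation}

\begin{claim}\label{cl:Q}
The weighting $Q$ has mass at most $k3^k$ and is $(2k12^k\sigma)$-spread.
\end{claim}
\begin{proof}
Fix $\gamma$, $A$, and a set $S_2$ disjoint from $A$. By (G2), averaging over $A'$ alone gives
\[\E\Big[(2/p)^{|(A\cap A')\sm D|}\one(S_2\subseteq A')\Big]\le\sum_{S'\subseteq A\sm D}(2/p)^{|S'|}p^{|S'|+|S_2|}\le3^kp^{|S_2|}\,.\]
Taking $S_2=\emptyset$ bounds the mass, as $\sum_\gamma m_\gamma\le k$. If $\emptyset\ne S\subseteq A\cup A'$, then at the cost of a factor $2$ we may assume that $S_1=S\cap A$ is non-empty. There are at most $4^k$ choices of $S_1$, and (G1) gives $\sum_\gamma m_\gamma\Prob_\gamma(S_1\subseteq A)\le k\sigma p^{|S_1|}$. Now apply the display with $S_2=S\sm S_1$.
\end{proof}

Maker \emph{monitors} each test, with $L=\sigma$, and the weighting $Q$ of each goal, with $L=2k12^k\sigma$. These weightings involve only sets of size at most $2k$. She will use $N^{O(1)}$ counters, so we can fix an integer $\ell=O(\log N)$ which is large enough for Lemmas~\ref{lem:mw} and~\ref{lem:coin}. Put
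\[\Lambda_s=(5+2\ell)^{2k-s}\qquad\text{and}\qquad\theta=2^{-k-2}/\ell\,.\]
If $C_0$ is large, then $\Lambda_0\le(\log N)^{C_0k}$ and $\Lambda_0L\le\theta$.

Maker \emph{decides} a selected element $x$ by Lemma~\ref{lem:coin}, with the following counters.
\begin{itemize}
\item For each monitored $P$ and each set $S$ with $|S|<2k$ contained in one of its sets, the counter $\partial_{S+x}P/(\Lambda_{|S|+1}Lp^{|S|+1})$, taken to be $0$ if $x\in S$.
\item For each goal, the counter $\partial_xZ/(\theta p)$.
\item The constant counter $1$.
\end{itemize}

To \emph{select} elements, Maker keeps a score $\pi_j$ for each goal $j$, initially $1$. She always selects an open element maximising $\sum_j\pi_jf_j(x)$. Suppose that she accepts $x$ and that Breaker replies by claiming the set $Y$ of open elements. Let $f_j^\circ$ denote $f_j$ just before $x$ was accepted. Maker then updates the scores as in Lemma~\ref{lem:mw}, with
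\begin{equation}\label{eq:scores}
u_j=\frac1{b\theta p}\sum_{y\in Y}f_j^\circ(y)\qquad\text{and}\qquad v_j=\frac{f_j^\circ(x)}{\theta p}\,.
\end{equation}
Her choice of $x$ ensures that $\sum_j\pi_j(u_j-v_j)\le0$. All these numbers have polynomial length, so the strategy is efficient.

\begin{proof}[Proof of Theorem~\ref{thm:maker}]
In sums over accepted or lost elements, each summand is evaluated just before the element is accepted or lost.

\begin{claim}\label{cl:upper}
At all times, each monitored $P$ satisfies $\partial_SP\le\Lambda_{|S|}Lp^{|S|}$ for $S\neq\emptyset$, and
\begin{equation}\label{eq:upper}
P+\frac1p\sum_{x\text{ accepted}}\partial_xP+\sum_{y\text{ lost}}\partial_yP\le25^k|P|+\Lambda_0L\,.
\end{equation}
\end{claim}
\begin{proof}
We use induction on time. While the claim holds, all counters lie in $[0,1]$, since by~\eqref{eq:compare} we have $\partial_xZ\le\partial_xQ\le\theta p$. So Lemma~\ref{lem:coin} applies up to and including the next decision.

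Let $s=|S|$. If $s=2k$ then $\partial_SP$ is constant and at most $Lp^s$, so assume $s<2k$. Deciding $x\notin S$ changes $\partial_SP$ by $(\xi/p-4)\partial_{S+x}P$, and losing $y\notin S$ changes it by $-4\partial_{S+y}P$. The first inequality of Lemma~\ref{lem:coin} gives
\[\sum_{x\text{ decided}}(\xi/p-4)\,\partial_{S+x}P+\frac1p\sum_{x\text{ accepted}}\partial_{S+x}P\le2\ell\Lambda_{s+1}Lp^s\,,\]
where both sums are over $x\notin S$. For $s\ge1$ the initial value of $\partial_SP$ is at most $5^{2k-s}Lp^s$, and $5^{2k-s}+2\ell\Lambda_{s+1}\le\Lambda_s$. For $s=0$ the initial value is at most $25^k|P|$, and we obtain~\eqref{eq:upper}.
\end{proof}

This proves (ii). The constant counter shows that $|M|\le2p|X|+\ell$, which bounds the number of rounds. Also $f_j\le\theta p$ throughout, so the numbers in~\eqref{eq:scores} lie in $[0,1]$.

To prove (i), fix a goal and let $\kappa_0=k75^k+1$. By Claim~\ref{cl:Q}, \eqref{eq:compare} and~\eqref{eq:upper},
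\begin{equation}\label{eq:h}
\frac1p\sum_{x\text{ accepted}}h(x)+\sum_{y\text{ lost}}h(y)\le\kappa_0\,.
\end{equation}

\begin{claim}\label{cl:lost}
We have $\sum_{y\text{ lost}}f(y)\le5^k2^{-C_0k}+(2\kappa_0+1)bp+\kappa_0\sqrt{kbp}$.
\end{claim}
\begin{proof}
The elements of $B_0$ contribute at most $5^k\E|A\cap B_0|$. Now consider a turn in which Maker accepts $x$ and Breaker replies with $Y$. Losing elements only lowers weights. So when $y\in Y$ is lost we have $f(y)\le f^\circ(y)+\partial_xf(y)/p$, where
\[\partial_xf(y)=\E\big[\one(y\in A,\ x\in\tau(y))\,w(\tau(y)\sm\{x,y\})\big]\]
is evaluated just before $x$ is accepted. By Lemma~\ref{lem:mw} and~\eqref{eq:h}, the terms $f^\circ(y)$ sum, over all turns, to at most
\[2b\sum_{x\text{ accepted}}f(x)+b\theta p\ell\le(2\kappa_0+1)bp\,.\]

We turn to the other terms. If $x\in\tau(y)$ then $y\notin\tau(x)$, by the definition of a marking. Since $w\ge1$, it follows that
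\[\partial_xf(y)\le\sum_{\gamma=(x,D)}m_\gamma w(D-x)\,\partial_yZ_\gamma\,,\]
where $\partial_yZ_\gamma=\E_\gamma[\one(y\in A\sm D)\,w((A\sm D)-y)]$. Expand $\sum_y(\partial_yZ_\gamma)^2$ as an expectation over pairs $A,A'$. Each pair contributes for at most $k$ elements $y\in(A\cap A')\sm D$, and each time it contributes at most $(2/p)^{|(A\cap A')\sm D|-1}w((A\cup A')\sm D)$. Hence $\sum_y(\partial_yZ_\gamma)^2\le kpQ_\gamma$. By the Cauchy--Schwarz inequality and $Q_\gamma\ge1$, we get $\sum_{y\in Y}\partial_yZ_\gamma\le\sqrt{kbp}\,Q_\gamma$. Therefore
\[\sum_{y\in Y}\partial_xf(y)\le\sqrt{kbp}\,h(x)\,.\]
Dividing by $p$ and summing over all turns, the claim follows from~\eqref{eq:h}.
\end{proof}

Initially $Z\ge2^{-k}$. Deciding $x$ changes $Z$ by $(\xi/p-1/2)\partial_xZ$. By the second inequality of Lemma~\ref{lem:coin}, these changes total at least $-\ell\theta/2=-2^{-k-3}$. Losing $y$ lowers $Z$ by $\partial_yZ/2$. Take $\lambda=2^{k+2}\kappa_0$. As $\kappa_0$ and $\lambda$ are $2^{O(k)}$, Claim~\ref{cl:lost} gives $\lambda\sum_{y\text{ lost}}f(y)\le2^{-k-2}$ for large $C_0$. So by~\eqref{eq:compare} and~\eqref{eq:h} the losses total at most $2^{-k-2}$. At the end $Z$ equals the left-hand side of (i), and it is at least $2^{-k}-2^{-k-3}-2^{-k-2}>2^{-k-1}$.
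\end{proof}

\section{Breaking with a dual solution}\label{sec:breaker}

The \emph{weight} of a family $\cG$ of sets is $\sum_{G\in\cG}p^{|G|}$. A \emph{$(p,\kappa)$-certificate} against a goal of rank at most $k$ consists of a family $\cG_0$ and families $\cG_{x,D}$, for $x\in D\subseteq X$, with the following properties.
\begin{itemize}
\item Each family has weight at most $\kappa$ and consists of non-empty sets of size at most $k$. The members of $\cG_{x,D}$ are disjoint from $D$.
\item For every winning set $A$ and every marking $\tau$ of it, $A$ contains a member of $\cG_0$ or a member of $\cG_{x,\tau(x)}$ for some $x\in A$.
\end{itemize}

\begin{theorem}\label{thm:breaker}
Let $0<p\le1$ and $\kappa\ge1$. Suppose that a $(p,\kappa)$-certificate against a goal of rank at most $k$ is given, and that $N\ge2^{k+1}$ exceeds both $|X|$ and the total number of sets in the certificate. Then Breaker has an efficient strategy which denies Maker this goal at bias $\kappa^k(\log N)^{O(k^2)}/p$.
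\end{theorem}
\begin{proof}
We first arrange that each family $\cG$ in the certificate satisfies
\begin{equation}\label{eq:flat}
\sum_{G\in\cG,\ G\supseteq S}p^{|G\sm S|}\le1\qquad\text{for all non-empty }S\,.
\end{equation}
If this fails for $S$, replace all members containing $S$ by $S$ itself. This reduces the weight and the number of sets, and we still have a certificate.

Breaker splits each move into two parts. If he runs out of unclaimed elements then Maker has no further move, so we ignore this case. Let $\ell=O(\log N)$ be an integer with $\ell\ge3\ln(2^kN)$, and put $\Lambda_s=\kappa(1+\ell)^{k-s}$.

\begin{claim}\label{cl:control}
Using $b_1=\lceil2/p\rceil$ elements per round, Breaker can ensure that at all times, for each $j\ge0$, each family has at most $\Lambda_0p^{-j}$ members with no element of Breaker and exactly $j$ unclaimed elements.
\end{claim}
\begin{proof}
Let $\omega$ equal $1$ on Maker's elements, $0$ on Breaker's, and $p$ elsewhere. For each family $\cG$ and set $S$ put $P_S=\sum_{G\in\cG,\,G\supseteq S}\omega(G\sm S)$. We show by induction on time that $P_S\le\Lambda_{|S|}$. The case $S=\emptyset$ gives the claim. Initially $P_S\le\kappa$ by~\eqref{eq:flat}, and $P_S$ is constant if $|S|=k$.

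Apply Lemma~\ref{lem:mw} with an index for each family and each set $S$ with $|S|<k$ contained in one of its members. For this index let $a(y)=P_{S+y}/\Lambda_{|S|+1}$, or $a(y)=0$ if $y\in S$. Breaker claims $b_1$ elements one after another, each maximising the current value of $\sum\pi a(y)$. Let $v$ be the average of the $b_1$ values $a(y)$ so obtained. Let $u=a(z)$, where $z$ is Maker's reply. Breaker's claims only lower the values of $a$, and $z$ was available to him, so $\sum\pi(u-v)\le0$.

In this round Breaker lowers $P_S$ by at least $pb_1v\Lambda_{|S|+1}\ge2v\Lambda_{|S|+1}$, and Maker raises it by at most $u\Lambda_{|S|+1}$. By Lemma~\ref{lem:mw}, we have $P_S\le\kappa+\ell\Lambda_{|S|+1}\le\Lambda_{|S|}$.
\end{proof}

Breaker also keeps a list of \emph{threats}, which at first consists of $\cG_0$. Suppose Maker has just claimed $x$. Call a set of size at most $k$ \emph{reachable from $x$} if it can be obtained from $\{x\}$ by steps $D\to D\cup G$, where $G\in\cG_{x,D}$ and Maker owns $G$ at this moment. For each reachable $D$, Breaker adds to the list all members of $\cG_{x,D}$ which contain an unclaimed element and no element of his own.

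If Maker never completes a threat, then she fails in this goal. Indeed, suppose that she eventually owns a winning set $A$. For $x\in A$, let $\tau(x)$ be a maximal subset of $A$ which was reachable from $x$ when she claimed $x$. The elements of $\tau(x)-x$ were claimed before $x$, so $\tau$ is a marking. Hence $A$ contains some $G\in\cG_0$, which is a threat, or some $G\in\cG_{x,\tau(x)}$. In the latter case, the maximality of $\tau(x)$ shows that Maker did not own all of $G$ just after claiming $x$. So $G$ became a threat at that time.

It remains to block the threats. A threat has \emph{level} $j$ if it contains no element of Breaker and exactly $j$ unclaimed elements. By Claim~\ref{cl:control}, at most $k\Lambda_0^{k-1}$ sets are reachable from $x$. So at most $\Lambda p^{-j}$ threats of level $j$ are listed in any one round, where $\Lambda=k\Lambda_0^k$. This bound covers $\cG_0$ too. For unclaimed $z$, let $d_j(z)$ be the number of threats of level $j$ containing $z$, counted with multiplicity. For each $j\in[k]$, Breaker claims in every round the
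\[b_2=\lceil4k\Lambda(1+\ln N)/p\rceil\]
elements with the largest $d_j$.

We show by downward induction on $j$ that $d_j\le p^{1-j}/2$ after each of his moves. Threats enter level $j$ by being listed, or by dropping from level $j+1$ when Maker claims one of their elements. At most $p^{-j}/2$ do the latter in a round, and none do if $j=k$. So at most $2k\Lambda p^{-j}$ units are poured into the cups $d_j$ per round. There are at most $N$ rounds, and Lemma~\ref{lem:cups} gives the required bound.

In particular $d_1<1$ whenever Maker moves, so she never completes a threat. The bias used is $b_1+kb_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $p=1/q$. A distribution on the marked winning sets of a goal is $(p,\sigma)$-good if and only if it gives non-positive mean to all the functions
\[\one(S\subseteq A)-\sigma p^{|S|}\qquad\text{and}\qquad\one(x\in A,\ \tau(x)=D)\big(\one(S\subseteq A)-p^{|S|}\big)\,.\]
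Here $S$ is non-empty, and in the second function $S\cap D=\emptyset$. We need only those $S$ and $D\cup S$ which lie in a winning set. This is a linear program with at most $2^{k^2}N$ variables and $N^{O(1)}$ constraints, so it can be solved in the stated time.

Suppose that it is feasible for every goal. Basic solutions have $N^{O(1)}$ outcomes. So for large $C$, Theorem~\ref{thm:maker} applies with $N^{O(1)}$ in place of $N$ and gives (a), the case $b=0$ being trivial.

Suppose that it is infeasible for some goal. By duality we can find multipliers $y_S\ge0$ and $y_{x,D,S}\ge0$ for which the corresponding combination of the functions is positive at every marked winning set. Put $Y_0=\sigma\sum_Sy_Sp^{|S|}$ and $Y_{x,D}=\sum_Sy_{x,D,S}\,p^{|S|}$. Then each $(A,\tau)$ satisfies
\begin{equation}\label{eq:dual}
\sum_{S\subseteq A}y_S+\sum_{x\in A}\ \sum_{S\subseteq A\sm\tau(x)}y_{x,\tau(x),S}>Y_0+\sum_{x\in A}Y_{x,\tau(x)}\,.
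\end{equation}
Let $\cG_0=\{S:y_S>2^{-k}Y_0\}$ and $\cG_{x,D}=\{S:y_{x,D,S}>2^{-k}Y_{x,D}\}$. Each of these families has weight at most $2^k/\sigma$. Since $A$ has at most $2^k$ subsets, \eqref{eq:dual} shows that they form a $(p,2^k/\sigma)$-certificate. Now (b) follows from Theorem~\ref{thm:breaker}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For rank $k$, find the least $q$ for which case (b) of Theorem~\ref{thm:criterion} holds. Summing (G1) over singletons shows that $q\le|X|$. Take $b_-=\lfloor2^{-Ck}(q-1)\rfloor$, and take $b_+$ from case (b). Since $b_-+1\ge2^{-Ck-1}q$, this gives the second assertion.

In general, let $k=\lfloor(\log N)^{1/3}\rfloor$, so that $2^{O(k^2)}$ is polynomial in $N$. Find $q$ and $b_-$ as above using only the winning sets of size at most $k$. We obtain a certificate against the small winning sets of some goal; it is empty if that goal has no small sets. Replace each larger winning set of this goal by one of its subsets of size $k+1$, which can only help Maker, and add these subsets to $\cG_0$. For $1/p=\max\{q,\lceil N^{1/k}\rceil\}$ they have total weight at most $1$. So Theorem~\ref{thm:breaker} gives $b_+\le qN^{1/k}(\log N)^{O(k^2)}$, as required.
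\end{proof}

\section{Making factors}\label{sec:factor}

We begin with two facts about the function $g$.

\begin{lemma}\label{lem:sparse}
If $F$ has a $\beta$-protectable vertex, then $F$ is $\beta$-sparse.
\end{lemma}
\begin{proof}
Otherwise let $U$ be minimal with $|U|\ge2$ and $g(U)<2-\beta$. Then $U$ spans two distinct edges $e,e'$, and by~\eqref{eq:anti} we may assume $e'\not\subseteq U_e$. As $g$ is submodular and $U_e$ is closed,
\[g(U\cap U_e)\le g(U)+g(U_e)-g(U\cup U_e)\le g(U)\,.\]
But $e\subseteq U\cap U_e\subsetneq U$, a contradiction.
\end{proof}

For each of the finitely many choices of $x$ and $(U_e)$, closedness amounts to finitely many non-strict rational upper bounds on $\beta$. For small $\beta$ the choice $U_e=e\cup\{x\}$ works. So if $F$ contains a cycle, then $\beta(F)$ exists, is rational, and satisfies $\beta(F)\le1/m_2(F)<1$.

From now on fix $\beta\in(0,1)$ and let $t=\lceil2/(1-\beta)\rceil$. An independent set $R$ in a graph is \emph{safe} if $g(U)\ge|R|+1-\beta$ for all $U\supsetneq R$. In a $\beta$-sparse graph, every set of at most one vertex is safe. A \emph{chain} is a union of $s\ge t$ graphs $B_1,\dots,B_s$, each $\beta$-sparse, together with distinct vertices $z_0,\dots,z_s$, such that $z_{i-1},z_i\in B_i$ and the graphs $B_i$ are otherwise disjoint. Its \emph{ends} are $z_0$ and $z_s$.

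\begin{lemma}\label{lem:chain}
A chain is $\beta$-sparse and its ends form a safe pair. Suppose we attach a chain to a $\beta$-sparse graph by identifying its ends with two distinct vertices. Then the result is $\beta$-sparse, and safe sets remain safe.
\end{lemma}
\begin{proof}
Glue two $\beta$-sparse graphs at a vertex $z$, and consider a set $U$ with parts $U_1,U_2$ in the two graphs. Then $g(U)=g(U_1)+g(U_2)-\one(z\in U)$. It follows that the union is $\beta$-sparse, and hence so is a chain.

Let $U$ properly contain the two ends. If $U$ contains every $z_i$, then $g(U)\ge1+s(1-\beta)\ge3$. Otherwise $U$ splits into two non-empty parts with no edge between them. One part has at least two vertices, so $g(U)\ge3-\beta$. Thus the ends are safe.

Consequently, adding a non-empty set of inner vertices of an attached chain to any set of old vertices raises $g$ by at least $1-\beta$. This gives the last assertion.
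\end{proof}

Now fix a small rational $\eps>0$, let $n$ be large, and put
\[p=1/\lfloor(\eps n)^\beta\rfloor\qquad\text{and}\qquad\sigma=1/\lfloor n^{(1-\beta)/2}\rfloor\,.\]
In all our applications of Theorem~\ref{thm:maker}, $k$ is a constant and $N=n^{O(1)}$, so $\sigma(\log N)^{C_0k}=o(1)$. We consider random injections $\phi$ of the vertex set of a fixed graph $J$ into $[n]$, with prescribed values on a set $R$. Such an injection is \emph{uniform} if it is otherwise uniformly distributed. It is \emph{partite} if the images of the vertices $z\notin R$ are independent and uniform in disjoint sets $V_z\subseteq[n]\sm\phi(R)$ of size at least $\eps n$. We write $A=\phi(E(J))$.

\begin{lemma}\label{lem:good}
If $R$ is safe and $\phi$ is uniform or partite, then $A$ satisfies {\rm(G1)}. If $\phi$ is partite and $U_e\supseteq R\cup e$ are closed sets satisfying~\eqref{eq:anti}, then $\tau(\phi(e))=\phi(E(J[U_e]))$ is a marking satisfying {\rm(G2)}.
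\end{lemma}
\begin{proof}
Up to $O(1)$ choices, the event $S\subseteq A$ determines $\phi$ on a set $U\supsetneq R$ spanning at least $|S|$ edges. Safety gives $|U\sm R|\ge\beta|S|+1-\beta$. So the event has probability $O(n^{\beta-1}p^{|S|})$, which proves (G1).

For (G2), the parts tell us which edge $e$ is mapped to the given element. Condition further on the restriction of $\phi$ to $U_e$. For $S$ disjoint from $\tau(\phi(e))$, the event $S\subseteq A$ is either impossible or determines $\phi$ on a set $U'\supseteq U_e$ with $e(U')\ge e(U_e)+|S|$. As $U_e$ is closed, $|U'\sm U_e|\ge\beta|S|$. So the probability is at most $(\eps n)^{-\beta|S|}\le p^{|S|}$.
\end{proof}

Put $\kappa_1=2^{k+1}(25^k+1)$, which does not depend on $\eps$.

\begin{lemma}\label{lem:build}
Let $J$ be a fixed $\beta$-sparse graph with between $1$ and $k$ edges. Take a blow-up of $J$ whose parts $V_z$ have size at least $\eps n$ and total size at most $n$, and whose edges are identified with distinct edges of $K_n$. Suppose that $bp\le2^{-C_0k}$ and that Breaker owns at most $2^{-C_0k}(\eps n)^2$ edges. Then within $2pn^2$ rounds Maker can efficiently own a non-empty family $\Phi$ of embeddings $\phi$ of $J$, with $\phi(z)\in V_z$ for all $z$, such that
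\begin{itemize}
\item[(a)] each element of $V_z$ is used by at most $\kappa_1|\Phi|/|V_z|$ of them, and
\item[(b)] if $\{z,z'\}$ is safe, each pair in $V_z\times V_{z'}$ is used by at most $\kappa_1|\Phi|/(|V_z||V_{z'}|)$ of them.
\end{itemize}
Moreover, she can find $\eps n/(\kappa_1v(J))$ vertex-disjoint members of $\Phi$.
\end{lemma}
\begin{proof}
Every edge of $J$ is closed. By Lemma~\ref{lem:good} with $R=\emptyset$ and $U_e=e$, a partite embedding is a good goal. It satisfies $\E|A\cap B_0|\le|B_0|/(\eps n)^2$. As tests, take the distributions of $A$ given the image of one vertex or of a safe pair. Apply Theorem~\ref{thm:maker}, and let $\Phi$ consist of the embeddings with $A\subseteq M$. Dividing (ii) by (i) gives (a) and (b). By (a), any maximal vertex-disjoint subfamily has the required size.
\end{proof}

The next proof uses the absorbing method~\cite{RRS}. Chains of cliques with a duplicated vertex were used for this purpose in~\cite{Nen,LN}. We connect them so that the absorber is one long path of bounded pieces, which can be found by depth-first search.

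\begin{proof}[Proof of Theorem~\ref{thm:factor}{\rm(a)}]
Let $r=v(F)$, let $x$ be $\beta$-protectable, and fix a $\beta$-sparse link. By Lemma~\ref{lem:sparse}, $F$ is $\beta$-sparse.

We first define the \emph{gadget} $\Gamma$. It has $2r-1$ \emph{slots}: $r-1$ on the left, $r-1$ on the right, and one in the middle. Each slot has a vertex called its \emph{hub}. For each set $I$ of $r$ slots, take a new copy $F_I$ of $F$ with vertices indexed by $I$. Join each vertex of $F_I$ to the hub of its slot by a new chain of $t$ links glued at their tips. Let $\Gamma^*$ be obtained from $\Gamma$ by identifying all left hubs, and identifying all right hubs. By Lemma~\ref{lem:chain}, $\Gamma^*$ is $\beta$-sparse and its two identified vertices form a safe pair.

For $z\in V(F)-x$, let $J_z$ be the chain of $2t$ copies of $F$ glued alternately at $z$ and at $x$, with both ends being copies of $x$. Let $k$ bound the number of edges of $\Gamma$ and of each $J_z$. Choose constants $\gamma\gg\eta\gg\eps\gg c>0$, each sufficiently small in terms of the previous ones and of $F$, $\Gamma$ and $k$.

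Maker will apply Theorem~\ref{thm:maker} a number of times which is bounded independently of $c$, each time for at most $2pn^2$ rounds. During all this, Breaker claims $O(bpn^2)=O(cn^2)$ edges. So the conditions of Lemma~\ref{lem:build} hold throughout.

\smallskip\noindent\emph{Stage 1: protecting the vertices.}
Fix disjoint sets $Y_z$ of size $\eta n$, for $z\in V(F)-x$, and call their union $Y$ the \emph{reservoir}. For each vertex $v$ of $K_n$, take as a goal the partite embedding of $F$ with $\phi(x)=v$ and parts $Y_z-v$. It is good by Lemma~\ref{lem:good}. We use two kinds of test. The first is the distribution of a uniform embedding of $J_z$ with prescribed ends. For the second, take the distribution of a uniform embedding of $F$ with one prescribed image, and keep only the outcomes in which a second vertex also has a prescribed image. This has mass $O(1/n)$.

Put $\mu=n^{r-1}p^{e(F)}$ and $\alpha=2^{-k-1}(\eta/2)^{r-1}$. By Theorem~\ref{thm:maker}, Maker obtains a graph $M$ with the following properties.
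\begin{itemize}
\item[(P1)] For each $v$ there is a set $\Phi_v$ of at least $\alpha\mu$ embeddings of $F$ in $M$ which send $x$ to $v$ and all other vertices into $Y$.
\item[(P2)] Each $J_z$ has at most $\kappa_1\mu^{2t}/n$ embeddings in $M$ with any given ends.
\item[(P3)] Any two given vertices lie together in $o(\mu)$ embeddings of $F$ in $M$.
\end{itemize}
The \emph{body} of an embedding in $\Phi_v$ is its vertex set without $v$.

\begin{claim}\label{cl:expand}
Let $W$ and $W'$ be vertex sets with $1\le|W|\le(r+1)\eps n$ and $|W'|\le2r|W|$. Then fewer than $\alpha\mu|W|/4$ members of $\bigcup_{v\in W}\Phi_v$ have a body meeting $W'$.
\end{claim}
\begin{proof}
Otherwise, for some $z$, at least $\alpha\mu|W|/(4r)$ of them send $z$ into $W'$. View each of these as an edge from $\phi(x)$ to $\phi(z)$, in a bipartite multigraph between disjoint copies of $W$ and $W'$. This multigraph has a subgraph of minimum degree at least $\alpha'\mu$, where $\alpha'=\alpha/(4r(2r+1))$.

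Walk $2t$ steps in this subgraph from a fixed vertex of $W$. At each step use an embedding which meets the previous ones only in the current vertex. By (P3) there are always at least $\alpha'\mu/2$ choices. We obtain $(\alpha'\mu/2)^{2t}$ embeddings of $J_z$ with one end fixed and the other in $W$. By (P2) there are at most $(r+1)\eps\kappa_1\mu^{2t}$ of these, which is a contradiction for small $\eps$.
\end{proof}

\begin{claim}\label{cl:cover}
Every set $W$ of at most $(r+1)\eps n$ vertices can be covered by vertex-disjoint copies of $F$ in $M[W\cup Y]$.
\end{claim}
\begin{proof}
By Claim~\ref{cl:expand}, each non-empty $W_0\subseteq W$ has a vertex $v$ for which fewer than $\alpha\mu/4$ members of $\Phi_v$ have a body meeting $W_0$. Choosing vertices from last to first, we can therefore order $W$ as $v_1,v_2,\dots$ so that at least $3\alpha\mu/4$ members of $\Phi_{v_i}$ have a body avoiding $v_1,\dots,v_{i-1}$. Let $\mathcal F_i$ be the family of these bodies. By Claim~\ref{cl:expand} again, Theorem~\ref{thm:haxell} applies and gives pairwise disjoint bodies, one for each $v_i$.

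Go through $W$ in order, and keep the copy chosen for $v_i$ unless $v_i$ lies in a copy kept earlier. The kept copies cover $W$. They are disjoint, since no body contains an earlier vertex of $W$.
\end{proof}

\smallskip\noindent\emph{Stage 2: a long path of gadgets.}
Outside $Y$, choose two families of $\gamma n$ ordered $(r-1)$-tuples of vertices, all disjoint, and call the tuples \emph{stations}. These two families will be the parts for the two identified vertices of $\Gamma^*$. For each other vertex of $\Gamma^*$ choose a new part of $n/(2v(\Gamma^*))$ vertices.

Each neighbour of an identified vertex is adjacent in $\Gamma$ to just one of the hubs concerned. If this is the $i$th hub, we identify its edges to a station with its edges to the $i$th vertex of that station. In this way an embedding of $\Gamma^*$ becomes a copy of $\Gamma$ joining two stations. Its \emph{interior} is its set of vertices outside these stations. Maker obtains a family $\Phi$ of such gadgets by Lemma~\ref{lem:build}.

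She now runs depth-first search on the stations. The search may move from the current station to an unvisited one along any gadget of $\Phi$ whose interior avoids the interiors of all gadgets used so far. It uses at most $2\gamma n$ gadgets. By Lemma~\ref{lem:build}(a), their interiors meet at most $4\gamma\kappa_1v(\Gamma^*)^2|\Phi|\le|\Phi|/2$ members of $\Phi$. Every other member was available throughout, so it joins a station to one of its ancestors in the search forest. By Lemma~\ref{lem:build}(b), these members join at least $(\gamma n)^2/(2\kappa_1)$ distinct pairs of stations. Hence the forest has depth at least $\gamma n/(4\kappa_1)$.

So Maker finds stations $s_0,\dots,s_m$ and gadgets $\Gamma_1,\dots,\Gamma_m$ with disjoint interiors, where $\Gamma_i$ joins $s_{i-1}$ to $s_i$ and $m\ge\gamma n/(4\kappa_1)\ge|Y|$. The other gadgets and stations are discarded, and their vertices count as unused.

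\smallskip\noindent\emph{Stage 3: attaching the reservoir.}
Maker joins vertices of $Y$ to distinct middle hubs of $\Gamma_1,\dots,\Gamma_m$ by vertex-disjoint links, whose other vertices are unused and lie outside $Y$. As long as $\eps n$ vertices of $Y$ are unattached, so are $\eps n$ middle hubs, and Lemma~\ref{lem:build} gives her a linear number of further links. There is room for them because $\gamma$ and $\eta$ are small. After a bounded number of applications, fewer than $\eps n$ vertices of $Y$ are unattached. The gadgets on the path and these links form the \emph{absorber}.

\smallskip\noindent\emph{Stage 4: tiling.}
By a bounded number of applications of Lemma~\ref{lem:build} to $F$, Maker covers all but at most $r\eps n$ of the vertices outside $Y$ and the absorber with disjoint copies of $F$. This ends her strategy, all of which is efficient.

\smallskip
We show that her graph now has an $F$-factor. Let $W$ consist of the vertices left over in Stage~4 and the unattached vertices of $Y$. Cover $W$ by Claim~\ref{cl:cover}. What remains is the absorber, less some of the attached vertices of $Y$.

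The absorber is partitioned into \emph{items}, one for each hub. An item consists of the hub and all the chains and links attached to it, so it is a tree of links glued at their tips. Deleting any tip $u$ from an item leaves a graph with an $F$-factor: delete from each link its tip nearer to $u$, and tile what is left of that link. In particular, each item has $1$ modulo $r$ vertices. Call an item \emph{spent} once one of its tips has been covered, and then tile the rest of it. At present the spent items are those whose vertex in $Y$ has been covered.

Process $\Gamma_1,\dots,\Gamma_m$ in order. When we reach $\Gamma_i$, all $r-1$ items at $s_i$ are unspent. Suppose that $j$ items are unspent among the $r-1$ items at $s_{i-1}$ and the middle item of $\Gamma_i$. If $j=0$, do nothing. Otherwise let $I$ consist of these $j$ slots and $r-j$ slots at $s_i$, and use the copy $F_I$ in $\Gamma_i$. This spends exactly the items in $I$.

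At the end, everything is tiled except for at most $r-1$ items at $s_m$. Since $r$ divides $n$, their number is divisible by $r$, and so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}{\rm(b)}]
Let $\beta=\beta(F)$, and now take $p=1/\lceil n^\beta\rceil$. Breaker fixes a vertex $v$ and prevents all copies of $F$ containing $v$. Let $\cG_0=\emptyset$. For an edge set $D$ with $|D|\le e(F)$ and $e\in D$, let $\cG_{e,D}$ consist of all sets $G$ of between $1$ and $e(F)$ edges which are disjoint from $D$ and touch at most $\beta|G|$ vertices outside $V(D)+v$. Each of these families has weight $O(1)$.

Suppose that they do not form a certificate. Then some copy of $F$ containing $v$ has a marking $\tau$ such that, for every edge $e$ of the copy, no member of $\cG_{e,\tau(e)}$ lies in the copy. Work inside this copy and put $U_e=V(\tau(e))+v$. Considering single edges $G$, we see that $\tau(e)$ contains all edges spanned by $U_e$. So the sets $U_e$ satisfy~\eqref{eq:anti}. Moreover, whenever $U'\supseteq U_e$ spans additional edges, we have $|U'\sm U_e|>\beta(e(U')-e(U_e))$. Thus the sets $U_e$ stay closed when $\beta$ is increased slightly, contrary to the definition of $\beta(F)$. Theorem~\ref{thm:breaker} completes the proof.
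\end{proof}

For the last assertion of Theorem~\ref{thm:factor}, note that duplicating a vertex $y$ of degree at most $1/\beta$ in a $\beta$-sparse graph gives a $\beta$-sparse link. Indeed, adding the duplicate to a set of original vertices does not decrease $g$. If $\delta(F)\le m_2(F)$, then such a vertex exists for $\beta=\beta(F)$, because $\beta(F)\le1/m_2(F)$.

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
Part (a) is Lemma~\ref{lem:build} with $J=H$ and $\beta=1/m_2(H)$.

For (b) take $\beta=2/(\Delta+3)$, and for (c) take $\beta=1/2$. Let $x$ be any vertex of $F$ and put $U_e=e\cup\{x\}$. These sets satisfy~\eqref{eq:anti}. Adding $u$ vertices to a set of at most three vertices adds at most $\min\{\Delta u,(\Delta+3)u/2\}\le u/\beta$ edges. So each $U_e$ is closed, $x$ is $\beta$-protectable, and $F$ is $\beta$-sparse.

Duplicate any vertex of $F$. In case (c) the resulting link is $\beta$-sparse by the remark above. In case (b) it suffices to check sets $U$ of size $u\ge3$ which contain both tips. With $d=\min\{\Delta,u-2\}$ we have
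\[2e(U)\le(u-1)d+2d=(u-2)d+3d\le(u-2)(\Delta+3)\,,\]
so $g(U)\ge2$. In both cases Theorem~\ref{thm:factor}(a) applies.
\end{proof}

\end{document}
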